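\documentclass{article}

\usepackage[a4paper,left=2.5cm,right=2.5cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
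\newcommand{\MC}{\operatorname{MC}}
\newcommand{\Hpar}{\mathrm{H}^1_{\mathrm{par}}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\iu}{\mathrm{i}}

\title{Families of unitary local systems that do not come from curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $d\geqslant2$ and $N\geqslant 2d$ we construct a smooth projective variety of dimension $d$ whose $\U(N)$-character variety has a connected component homeomorphic to $\CP^{N-2d+1}$. Every representation in this component has dense image in $\mathrm{PU}(N)$, and none factors through a variety of smaller dimension, even after a ramified cover. This solves a problem of D.~Arapura. The same holds for $\U(p,q)$, with Zariski density in place of density, and gives compact components for non-compact groups in every dimension. The representations act on the parabolic cohomology of rank two local systems on a punctured sphere, whose weights are chosen to prescribe the Hodge numbers.
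\end{abstract}

{\small\textbf{Keywords.} Character varieties, K\"ahler groups, Parabolic bundles, Middle convolution.

\textbf{2020 Mathematics Subject Classification.} 14F35, 14M35, 14D07, 14H60}

\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex projective variety and $G$ a real reductive group. The character variety $\XX(X,G)$ parametrizes the reductive representations $\pi_1(X)\to G$ up to conjugation. Representations deform freely when $X$ is a curve of genus at least two. In higher dimension deformations are scarce, and it is an old question to what extent they are all pulled back from curves.

In rank two they are: C.~Simpson proved in \cite{Sim91} that a non-rigid Zariski dense representation into $\SL(2,\C)$ factors projectively through an orbifold curve. K.~Zuo showed in \cite{Zuo} that a non-rigid Zariski dense representation into $\SL(N,\C)$ factors, after a finite cover and a modification, through a variety of dimension at most $N-1$. In the other direction, Simpson constructed in \cite{Sim93} families of local systems that are not pulled back from a curve, even when $X$ is replaced by a variety mapping onto it. They are higher direct images of local systems of rank one.

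However, the natural Hermitian form on a higher direct image is the intersection form, which is usually indefinite. D.~Arapura, who revisited Simpson's construction, therefore posed the following problem \cite[Problem 3.2]{Ara}: \emph{find a smooth projective variety with an infinite family of irreducible unitary representations which do not come from curves} in the above sense. Characters of an abelian surface, or tensor products on a product of two curves, satisfy the non-factorization condition for trivial reasons, so a solution should exclude these as well.

A unitary character variety is compact, and compact components also occur for some non-compact groups. They were found in relative character varieties of punctured spheres by Benedetto--Goldman \cite{BG} and Deroin--Tholozan \cite{DT} in rank two, by Tholozan--Toulisse \cite{TT} for $\SU(p,q)$, and by Feng--Zhang \cite{FZ} for $\mathrm{SO}_0(2,q)$. These examples live on curves too.

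In this article, we solve Arapura's problem in every dimension, and we treat the definite and the indefinite unitary groups together.

\begin{theorem}\label{thm:main}
Let $d\geqslant2$, and let $p,q\geqslant0$ satisfy $N:=p+q\geqslant2d$. There exist a smooth projective variety $X$ of dimension $d$ with $b_1(X)=0$ and a Zariski closed subset $\Xi\subsetneq X$ such that $\XX(X,\U(p,q))$ has a connected component homeomorphic to $\CP^{N-2d+1}$, every point $[\rho]$ of which has the following properties:
\begin{itemize}
\item[(1)] The Zariski closure of the image of $\rho$ in $\GL(N,\C)$ contains $\SL(N,\C)$. In particular, if $pq=0$, the Euclidean closure of the image contains $\SU(N)$;
\item[(2)] The pull-back of $\rho$ to the normalization of any irreducible curve in $X$ not contained in $\Xi$ has infinite image;
\item[(3)] Let $h\colon X'\to X$ be a surjective morphism from a smooth projective variety. Then $h^*\rho$ is not pulled back from a variety of dimension less than $d$. More generally, it is not a subquotient of a tensor product of representations of $\pi_1(X')$, each of which is pulled back from such a variety or has virtually solvable image.
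\end{itemize}
\end{theorem}

The case $p=0$ answers Arapura's problem. The smallest example is a two-sphere of representations into $\U(4)$ on a projective surface. By Zuo's theorem the rank has to grow at least linearly with $d$. We do not treat the range $d<N<2d$.

We deduce Theorem \ref{thm:main} from a statement about weights on a sphere with $s+1\geqslant4$ punctures. A \emph{weight} is a tuple $(\alpha,\mu)=(\alpha_0,\dots,\alpha_s,\mu)$ of rational numbers in $(0,1)$ such that $|\alpha|+2d\mu$ is an integer, where $|\alpha|=\sum_j\alpha_j$. Let $\ell$ be its least common denominator and put
\[\lambda_j=\exp(2\pi\iu\alpha_j),\qquad \zeta=\exp(2\pi\iu\mu).\]
A weight determines a compact space $\MM(\alpha,\mu)$ of unitary local systems of rank two on the punctured sphere (Definition \ref{defn:type}).

\begin{theorem}\label{thm:main2}
Let $(\alpha,\mu)$ be a weight such that $\MM(\alpha,\mu)$ is non-empty and
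\begin{itemize}
\item[(W1)] $\zeta^d\prod_{j\in J}\lambda_j\neq1$ for every $J\subset\{0,\dots,s\}$;
\item[(W2)] $\zeta^k$ and $\lambda_j\zeta^k$ have order at least $6$ for $1\leqslant k\leqslant d$ and $0\leqslant j\leqslant s$;
\item[(W3)] for some integer $c$ prime to $\ell$, the fractional parts $\beta_j=\{c\alpha_j\}$ and $\nu=\{c\mu\}$ satisfy $|\beta|+2d\nu=3$ and $\beta_j+d\nu<1$ for all $j$.
\end{itemize}
Put $N=2d+s-3$, $p=|\alpha|+2d\mu-2$ and $q=N-p$. Then there exist a smooth projective variety $X$ of dimension $d$ with $b_1(X)=0$, a Zariski closed subset $\Xi\subsetneq X$, and a homeomorphism from $\MM(\alpha,\mu)$ onto an open and closed subset of $\XX(X,\U(p,q))$ whose points have properties (1)--(3) of Theorem \ref{thm:main}.
\end{theorem}

Several ingredients are borrowed. Our local systems are higher rank versions of those of Deligne--Mostow \cite{DM}. As representations of braid groups they are instances of the Long--Moody construction \cite{Long} and of Katz's middle convolution \cite{Katz96,Har}, whose Hermitian forms are studied in \cite{DW,Neg}. The technique of choosing the weights so that a space of sections on $\CP^1$ vanishes, or so that the underlying bundle is forced, is used in \cite{Bau,DM,Mon,TT,FZ}. Detecting infinite monodromy on a Galois conjugate is classical, see for instance \cite{BH}. Finally, $X$ is obtained from Hirzebruch's Kummer covers \cite{Hir} by the Godeaux--Serre construction \cite{Ser}.

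The main difficulty is property (2). A unitary local system has constant period map, so Hodge theory does not see that it varies along a curve. Nor can we simply use the period map of a Galois conjugate, since the conjugates of a unitary local system on the sphere need not be unitary. Instead we construct one nowhere vanishing holomorphic section of a conjugate and show that its periods decay at infinity. Liouville's theorem then rules out finite monodromy on any curve in the configuration space.

\paragraph{Structure of the article} Section \ref{sec:pre} collects the facts we quote. In Section \ref{sec:constr} we construct the local systems, compute their signature and descend them to a projective variety. Theorem \ref{thm:main2} is proved in Section \ref{sec:cc}. In Section \ref{sec:proj} we choose weights for which $\MM(\alpha,\mu)$ is a projective space and obtain Theorem \ref{thm:main}.

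\section{Preliminaries}\label{sec:pre}

\subsection{Character varieties}

Varieties are complex and irreducible. For a finitely generated group $\Gamma$ and $G=\U(p,q)$, let $\XX(\Gamma,G)$ be the space of completely reducible homomorphisms $\Gamma\to G$ modulo conjugation by $G$, with the quotient topology. It is Hausdorff. We write $\XX(X,G)$ when $\Gamma=\pi_1(X)$, and we identify a local system with its monodromy representation.

\subsection{Parabolic cohomology}\label{sec:par}

Let $S\subset\CP^1$ be finite and non-empty, let $\iota\colon\CP^1\setminus S\to\CP^1$ be the inclusion, and let $\bL$ be a complex local system of rank $r$ on $\CP^1\setminus S$. Its local monodromy $M_b$ at $b\in S$ is the parallel transport along a small counter-clockwise loop. The \textbf{parabolic cohomology} of $\bL$ is
\[\Hpar(\bL):=\operatorname{im}\left(\mathrm H^1_c(\CP^1\setminus S,\bL)\to \mathrm H^1(\CP^1\setminus S,\bL)\right)=\mathrm H^1(\CP^1,\iota_*\bL).\]
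If $\bL$ is irreducible and $r\geqslant2$, the Euler characteristic of $\iota_*\bL$ gives
\begin{equation}\label{eq:dim}
\dim\Hpar(\bL)=\sum_{b\in S}\operatorname{rank}(M_b-1)-2r.
\end{equation}
By Poincar\'e duality, a flat non-degenerate Hermitian form on $\bL$ induces a non-degenerate Hermitian form $\iu\int\langle\,\cdot\wedge\cdot\,\rangle$ on $\Hpar(\bL)$. If an irreducible $\bL$ of rank at least two varies continuously and the conjugacy classes of the $M_b$ are fixed, then the spaces of parabolic cocycles and of coboundaries have constant dimension. Hence $\Hpar(\bL)$ and its form vary continuously.

Suppose that the $M_b$ are diagonalizable with eigenvalues of modulus one. Near $b$, choose a coordinate $z$ and a multivalued flat frame $(e_i)$ with $M_be_i=\exp(2\pi\iu w_i)e_i$ and $0\leqslant w_i<1$. We call the $w_i$ the \textbf{local weights} of $\bL$ and denote by $|\bL|$ their sum over all $i$ and $b$. The single-valued frames $(z^{-w_i}e_i)$ extend $\bL\otimes\OO$ to a vector bundle $\EE(\bL)$ on $\CP^1$. The flat connection $\nabla$ has logarithmic poles on it, with residues $\operatorname{diag}(-w_i)$. By the residue theorem and Riemann--Roch,
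\begin{equation}\label{eq:RR}
\deg\EE(\bL)=|\bL|,\qquad \dim \mathrm H^0\left(\CP^1,\EE(\bL)\otimes\Omega^1\right)\geqslant|\bL|-r.
\end{equation}

The following is a special case of Zucker's theorem \cite{Zuc}.

\begin{proposition}\label{prop:zucker}
If $\bL$ is unitary, then $\Hpar(\bL)$ is the orthogonal direct sum of the spaces $\mathrm H^{1,0}$ and $\mathrm H^{0,1}$ of square-integrable holomorphic and anti-holomorphic $\bL$-valued $1$-forms. The Hermitian form is positive on the first and negative on the second.
\end{proposition}

\begin{corollary}\label{coro:sign}
If $\bL$ is unitary and irreducible of rank $r\geqslant2$, then $\dim \mathrm H^{1,0}=|\bL|-r$.
\end{corollary}

\begin{proof}
Sections of $\EE(\bL)\otimes\Omega^1$ are square-integrable because $w_i<1$. So \eqref{eq:RR} gives $\dim \mathrm H^{1,0}\geqslant|\bL|-r$, and likewise $\dim \mathrm H^{0,1}\geqslant|\overline\bL|-r$. Since $|\bL|+|\overline\bL|=\sum_b\operatorname{rank}(M_b-1)$, both are equalities by \eqref{eq:dim}.
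\end{proof}

\subsection{Middle convolution}

Let $\bM$ be a local system on $\C\setminus T$, with $T$ finite, and let $\zeta=\exp(2\pi\iu\mu)\neq1$. The \textbf{middle convolution} $\MC_\zeta(\bM)$ is the local system on $\C\setminus T$ whose fibre at $y$ is the parabolic cohomology of the tensor product of $\bM$ with the rank one local system of branches of $(t-y)^\mu$. We use the following results of Katz \cite[Chapters 2, 3 and 6]{Katz96}; see \cite{DR00,DR07} for complex local systems.

\begin{proposition}\label{prop:katz}
Let $\bM$ be irreducible of rank at least two.
\begin{itemize}
\item[(1)] $\MC_\zeta(\bM)$ is irreducible, and $\MC_{\zeta^{-1}}(\MC_\zeta(\bM))\cong\bM$.
\item[(2)] The rank of $\MC_\zeta(\bM)$ and the conjugacy classes of its local monodromies at $T\cup\{\infty\}$ depend only on $\zeta$ and on the same data for $\bM$.
\end{itemize}
\end{proposition}

\subsection{Configuration spaces}\label{sec:conf}

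From now on we fix $d\geqslant2$, $s\geqslant3$ and distinct points $a_1,\dots,a_s\in\C$. We put $a_0=\infty$ and
\[\Sigma=\C\setminus\{a_1,\dots,a_s\},\qquad F=\{x\in\Sigma^d\mid x_i\neq x_k\mbox{ for }i\neq k\}.\]
Let $\overline F$ be the fibre over $(a_0,\dots,a_s)$ of the forgetful map $\overline{M}_{0,s+1+d}\to\overline M_{0,s+1}$. We recall its description from \cite{Knu,Keel}. It is a smooth projective compactification of $F$ whose boundary has simple normal crossings. The boundary components $D_I$ are indexed by the sets $I$ of at least two of the symbols $a_0,\dots,a_s,x_1,\dots,x_d$ which contain at most one $a_j$.

A meridian $\gamma_I$ of $D_I$ is obtained by placing the points of $I$, and no other marked point, in a small round disc and rotating this disc once. The disc is centred at a point of $I$, which is $a_j$ if $a_j\in I$. Since $F$ is a hyperplane complement, the $\gamma_I$ generate $\mathrm H_1(F,\Z)$.

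At every point of $D_I$, some cross-ratio of marked points is a local equation of $D_I$. Indeed, in the corresponding stable curve one can choose two pairs of marked points which are separated by the node of $D_I$ and by no other node. Note that cross-ratios are invertible functions on $F$.

Finally, forgetting $x_1$ is a fibration of $F$ with fibre $\Sigma'=\Sigma\setminus\{x_2,\dots,x_d\}$. The image $\Pi$ of $\pi_1(\Sigma')$ is normal in $\pi_1(F)$. The loops around the punctures of $\Sigma'$ are conjugates of the $\gamma_{\{a_j,x_1\}}$ and $\gamma_{\{x_1,x_i\}}$, and those around the finite punctures generate $\Pi$.

\section{Representations of projective groups via parabolic cohomology}\label{sec:constr}

In this section $(\alpha,\mu)$ is a weight satisfying (W1) and (W2), and $N,p,q$ are as in Theorem \ref{thm:main2}.

\subsection{The local systems and their signature}

\begin{definition}\label{defn:type}
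A local system $\bU$ of rank two on $\Sigma$ is \textbf{of type $(\alpha,\mu)$} if its local monodromy is conjugate to $\operatorname{diag}(1,\lambda_j)$ at $a_j$ for $j\geqslant1$, and to $\zeta^d\operatorname{diag}(1,\lambda_0)$ at $a_0$. We denote by $\MM(\alpha,\mu)$ the space of isomorphism classes of unitary local systems of this type.
\end{definition}

By (W1), every local system of type $(\alpha,\mu)$ is irreducible, since the local monodromies of a subsystem of rank one would have product $1$.

Let $\mathcal C=\{(x,t)\in F\times\Sigma\mid t\neq x_i\mbox{ for all }i\}$. This is a locally trivial fibration over $F$, with fibres $\Sigma_x=\Sigma\setminus\{x_1,\dots,x_d\}$. The branches of $\prod_i(t-x_i)^\mu$ span a unitary local system $\bK$ of rank one on $\mathcal C$, which depends only on $\zeta$ up to isomorphism. Given $\bU$ of type $(\alpha,\mu)$, we put $\bL=\bU\otimes\bK$ on $\mathcal C$ and write $\bL_x$ for its restriction to $\Sigma_x$. The spaces
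\[\bV(\bU)_x:=\Hpar(\bL_x)\]
form a local system $\bV(\bU)$ on $F$. We denote its monodromy by $\rho_\bU$. By definition,
\begin{equation}\label{eq:fibre}
\bV(\bU)|_{\Sigma'}\cong\MC_\zeta(\bU\otimes\bK'),
\end{equation}
where $\bK'$ is the local system on $\Sigma'$ of branches of $\prod_{i\geqslant2}(t-x_i)^\mu$.

\begin{proposition}\label{prop:V}
The representation $\rho_\bU$ has dimension $N$. Its restriction to $\Pi$ is irreducible and determines $\bU$ up to isomorphism. If $\bU$ is unitary, then $\rho_\bU$ takes values in $\U(p,q)$.
\end{proposition}

\begin{proof}
The local system $\bL_x$ is irreducible. It has local weights $(0,\alpha_j)$ at $a_j$ for $0\leqslant j\leqslant s$, and $(\mu,\mu)$ at each $x_i$. By \eqref{eq:dim} the dimension is $(s+1)+2d-4=N$. The second assertion follows from \eqref{eq:fibre} and Proposition \ref{prop:katz}(1). If $\bU$ is unitary, the induced Hermitian form on $\bV(\bU)$ is flat, and its positive part has dimension $|\alpha|+2d\mu-2=p$ by Corollary \ref{coro:sign}.
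\end{proof}

In particular, when $|\alpha|+2d\mu=2$ the weights force $\mathrm H^{1,0}=0$, and $\rho_\bU$ is unitary for all $\bU\in\MM(\alpha,\mu)$ at once.

\subsection{Monodromy at the boundary}

\begin{lemma}\label{lemma:boundary}
For every $\bU$ of type $(\alpha,\mu)$ and every $I$, we have $\rho_\bU(\gamma_I)^\ell=1$. Moreover:
\begin{itemize}
\item[(1)] for $j\geqslant1$, $\rho_\bU(\gamma_{\{a_j,x_1\}})$ is conjugate to $\operatorname{diag}(\lambda_j\zeta,1,\dots,1)$;
\item[(2)] the eigenvalues of $\rho_\bU(\gamma_{\{x_1,x_i\}})$ lie in $\{1,\zeta^2\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Delta$ be the disc which defines $\gamma_I$, and $\Delta'$ a slightly larger concentric disc. Let $k\geqslant1$ be the number of points $x_i$ in $I$. The monodromy of $\bL_x$ around the annulus $\Delta'\setminus\Delta$ has eigenvalues among $\zeta^k$ and the $\lambda_j\zeta^k$. These differ from $1$ by (W2), so $\bL_x$ has no cohomology on the annulus. The Mayer--Vietoris sequence gives
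\begin{equation}\label{eq:MV}
\Hpar(\bL_x)=\mathrm H^1(\Delta,\iota_*\bL_x)\oplus \mathrm H^1(\CP^1\setminus\Delta',\iota_*\bL_x).
\end{equation}

Extend the rotation of $\Delta$ to an isotopy $(\phi_\theta)_{0\leqslant\theta\leqslant2\pi}$ of $\CP^1$ which is the identity outside $\Delta'$. Parallel transport along the paths $\theta\mapsto(\phi_\theta(x),\phi_\theta(t))$ in $\mathcal C$ lifts $\phi_{2\pi}$ to $\bL_x$, and this lift induces $\rho_\bU(\gamma_I)$. Outside $\Delta'$ the point $t$ does not move, so the lift is multiplication by a power of $\zeta$. On $\Delta$ the map $\phi_{2\pi}$ is the identity too, and $\bU$ splits into two local systems of rank one. On the corresponding summand of $\bL_x$, the lift is multiplication by the monodromy of this rank one system times a power of $\zeta$. All these scalars are $\ell$-th roots of unity, so $\rho_\bU(\gamma_I)^\ell=1$ by \eqref{eq:MV}.

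If $a_0\notin I$, the power of $\zeta$ is $1$ outside $\Delta'$ and $\zeta^k$ on $\Delta$. This gives (2). In case (1) the scalars on $\Delta$ are $\zeta$ and $\lambda_j\zeta$. The first summand has non-trivial monodromy at one point of $\Delta$, so its $\mathrm H^1$ vanishes. The second has non-trivial monodromy at two points, so its $\mathrm H^1$ is a line.
\end{proof}

Hence all the $\rho_\bU$ factor through the single group
\[\Gamma:=\pi_1(F)\big/\big\langle\!\big\langle\,\gamma_I^\ell\mbox{ for all }I\,\big\rangle\!\big\rangle.\]
Its abelianization is $A:=\mathrm H_1(F,\Z/\ell)$, which is finite. We still write $\Pi$ for the image of $\Pi$ in $\Gamma$.

\subsection{Descent to a projective variety}

\begin{proposition}\label{prop:X}
There exist a smooth projective variety $X$ of dimension $d$, a surjective morphism $f\colon X\to\overline F$ and an isomorphism $\pi_1(X)\cong\Gamma$, such that the two induced maps $\pi_1(f^{-1}(F))\to\Gamma$, through $\pi_1(X)$ and through $\pi_1(F)$, agree. In particular $b_1(X)=0$.
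\end{proposition}

\begin{proof}
Let $Y$ be the normalization of $\overline F$ in the Galois cover of $F$ with group $A$. Suppose that $m$ boundary components pass through a point of $\overline F$. By Section \ref{sec:conf} they have local equations $z_1,\dots,z_m$ which are invertible on all of $F$. The winding numbers of these functions show that the $m$ meridians generate a subgroup $(\Z/\ell)^m$ of $A$. So above this point $Y$ is locally obtained by extracting $\ell$-th roots of $z_1,\dots,z_m$. Hence $Y$ is a smooth projective variety, with ramification index $\ell$ over every $D_I$.

By \cite{Ser}, $A$ acts freely on some simply connected smooth projective surface $Z$. The quotient $\widehat X=(Y\times Z)/A$ is smooth and projective, and it maps to $Y/A=\overline F$. Over $F$ it is a fibre bundle with fibre $Z$, so the preimage of $F$ has fundamental group $\pi_1(F)$. The complement of this preimage is a divisor. Its components lie over the $D_I$, and their meridians are conjugates of the $\gamma_I^\ell$. Therefore $\pi_1(\widehat X)=\Gamma$.

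Let $X\subset\widehat X$ be the intersection of two general very ample divisors. As $d\geqslant2$, the Lefschetz theorem gives $\pi_1(X)=\Gamma$. Every fibre of $\widehat X\to\overline F$ is a projective surface, so it meets $X$. Thus $X\to\overline F$ is surjective.
\end{proof}

The morphism $f$ is generically finite. We let $\Xi\subsetneq X$ be the union of $f^{-1}(\overline F\setminus F)$ and of the closed set of points which are not isolated in their fibre.

\section{Compact components in \texorpdfstring{$\XX(X,\U(p,q))$}{X(X,U(p,q))}}\label{sec:cc}

In this section the weight satisfies (W1)--(W3). By Section \ref{sec:constr} we have a continuous map
\[\Psi\colon\MM(\alpha,\mu)\longrightarrow\XX(\Gamma,\U(p,q))=\XX(X,\U(p,q)),\qquad \bU\longmapsto[\rho_\bU].\]

\subsection{The image of \texorpdfstring{$\Psi$}{Psi}}

\begin{proposition}\label{prop:open}
The map $\Psi$ is a homeomorphism onto an open and closed subset.
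\end{proposition}

\begin{proof}
It is injective by Proposition \ref{prop:V}. Its source is compact and its target is Hausdorff, so it is a homeomorphism onto a closed subset. Let $\rho_n\colon\Gamma\to\U(p,q)$ be a sequence converging to $\rho=\rho_\bU$. We must show that $[\rho_n]$ lies in the image of $\Psi$ for large $n$.

Let $\bV_n$ be the local system on $\Sigma'$ defined by $\rho_n$. Irreducibility is an open condition, and two sufficiently close matrices of order dividing $\ell$ are conjugate. So for large $n$, $\bV_n$ is irreducible and has the same local monodromy classes as $\MC_\zeta(\bU\otimes\bK')$. By Proposition \ref{prop:katz}, $\bM_n:=\MC_{\zeta^{-1}}(\bV_n)$ has rank two and the same local monodromy classes as $\bU\otimes\bK'$. In particular its monodromy at $x_2,\dots,x_d$ is the scalar $\zeta$. Hence $\bM_n=\bU_n\otimes\bK'$ for a local system $\bU_n$ on $\Sigma$ of type $(\alpha,\mu)$.

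The Hermitian form of $\bV_n$ induces a flat Hermitian form on $\bM_n$. By the continuity noted in Section \ref{sec:par}, $\bM_n$ with its form converges to $\bU\otimes\bK'$ with a flat non-degenerate Hermitian form. The limit form is definite by Schur's lemma, because $\bU\otimes\bK'$ is irreducible and unitary. Thus $\bU_n\in\MM(\alpha,\mu)$ for large $n$, and $\bU_n\to\bU$.

Choose representatives $\rho_n'$ of $\Psi(\bU_n)$ converging to $\rho$. By \eqref{eq:fibre} and Proposition \ref{prop:katz}(1), some $g_n\in\GL(N,\C)$ conjugates $\rho_n|_\Pi$ to $\rho'_n|_\Pi$. Since $\Pi$ is normal and acts irreducibly,
\[g_n\rho_ng_n^{-1}=\chi_n\rho_n'\]
for a character $\chi_n$ of $\Gamma$. Every limit point of $g_n/\|g_n\|$ commutes with $\rho(\Pi)$, so it is a non-zero scalar. After rescaling we may therefore assume $g_n\to1$. Then $\chi_n\to1$, and $\chi_n=1$ for large $n$ because $\Gamma$ has finitely many characters. Finally, an irreducible representation preserves at most one Hermitian form up to a real factor. So $g_n$ multiplies the form defining $\U(p,q)$ by a real number, which tends to $1$. A multiple of $g_n$ then lies in $\U(p,q)$, and $[\rho_n]=\Psi(\bU_n)$.
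\end{proof}

\subsection{The Zariski closure}

A \textbf{pseudo-reflection} is a linear automorphism $\tau$ with $\operatorname{rank}(\tau-1)=1$. We use the following theorem of Kazhdan--Margulis, Gabber and Beukers--Heckman \cite[Theorem 1.4]{Katz90}: a semisimple Lie subalgebra of $\operatorname{End}(V)$ which acts irreducibly and is normalized by a pseudo-reflection of determinant different from $\pm1$ is equal to $\mathfrak{sl}(V)$.

\begin{proposition}\label{prop:dense}
For every $\bU$ of type $(\alpha,\mu)$, the Zariski closure $G$ of $H:=\rho_\bU(\Pi)$ contains $\SL(N,\C)$.
\end{proposition}

\begin{proof}
The group $H$ acts irreducibly on $V=\C^N$, so $G$ is reductive. By Lemma \ref{lemma:boundary} and (W2), $H$ is generated by elements whose spectrum lies in a set $\{1,\lambda\}$ with $\lambda\neq-1$, and it contains a pseudo-reflection $\tau$ of finite order at least $6$.

First, $H$ is primitive. Otherwise it would permute transitively the summands of a non-trivial decomposition of $V$, and some generator would act on them with a cycle of length $m\geqslant2$. Its spectrum would then contain a coset of the $m$-th roots of unity, which is impossible.

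Next, the identity component $G^0$ does not consist of scalars. Otherwise $H$ would be finite modulo scalars. The normal subgroup $R$ generated by the conjugates of $\tau$ would then be finite, since $\det(R)$ is finite, and so it would preserve a positive Hermitian form. The group $R$ is not abelian, for its weight spaces would contradict primitivity. Hence two conjugates of $\tau$ do not commute, and their non-trivial eigenlines are neither equal nor orthogonal. On the plane spanned by these lines they induce two rotations in $\mathrm{PU}(2)\cong\mathrm{SO}(3)$, of order at least $6$, with distinct axes. No finite subgroup of $\mathrm{SO}(3)$ contains such a pair.

By primitivity $V$ is isotypic under $G^0$. So $V=V'\otimes V''$, where $G^0$ acts irreducibly on $V'$ and trivially on $V''$, and every element of $G$ has the form $g'\otimes g''$. By the previous paragraph $\dim V'\geqslant2$. Write the eigenvalues of $\tau$ as $u_iv_k$, with $u_1v_1\neq1$ and all the others equal to $1$. If $\dim V''\geqslant2$, this contradicts $(u_1v_1)(u_2v_2)=(u_1v_2)(u_2v_1)$. Therefore $G^0$ acts irreducibly on $V$, and so does the derived algebra of its Lie algebra. The theorem quoted above finishes the proof.
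\end{proof}

\subsection{Infinite monodromy on curves}

\begin{theorem}\label{thm:curves}
Let $\bU$ be of type $(\alpha,\mu)$, and let $\psi\colon C\to F$ be a non-constant morphism from a smooth algebraic curve. Then $\psi^*\bV(\bU)$ has infinite monodromy.
\end{theorem}

Let $c,\beta,\nu$ be as in (W3), and let $\sigma$ be a field automorphism of $\C$ which raises the $\ell$-th roots of unity to the power $c$. Then $\bU^\sigma$ is irreducible of type $(\beta,\nu)$. Since cohomology commutes with change of the coefficient field, $\bV(\bU)^\sigma\cong\bV(\bU^\sigma)$. Finiteness of monodromy is preserved by $\sigma$. So \emph{for the rest of this subsection we assume that $\bU$ is irreducible of type $(\beta,\nu)$}, where
\begin{equation}\label{eq:W3}
|\beta|+2d\nu=3,\qquad \beta_j+d\nu<1\quad(0\leqslant j\leqslant s).
\end{equation}
We do not assume that $\bU$ is unitary.

The local weights of $\bU$ are $(0,\beta_j)$ at $a_j$ for $j\geqslant1$, and $(d\nu,\beta_0+d\nu)$ at $a_0$. By \eqref{eq:RR}, the bundle $\EE=\EE(\bU)$ has degree $3$, and there is a non-zero section
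\[\eta\in \mathrm H^0(\CP^1,\EE\otimes\Omega^1).\]
Let $\kappa$ denote a branch of $\prod_i(t-x_i)^\nu$, regarded as a flat section of $\bK$. Then $\mathbf 1:=\prod_i(t-x_i)^{-\nu}\cdot\kappa$ is a single-valued holomorphic frame of $\bK\otimes\OO$ on $\mathcal C$. We put
\[\omega_x:=\eta\otimes\mathbf 1,\]
a holomorphic $\bL_x$-valued $1$-form on $\Sigma_x$.

Near each puncture $b$ of $\Sigma_x$, including $\infty$, the form $\omega_x$ is a sum of terms $z^{-w}u(z)\,e\,\dd z$. Here $u$ is holomorphic at $b$, and $e$ is a flat section of $\bL_x$ of local weight $w<1$. Integrating from $b$, we get a single-valued primitive $P_b$ of $\omega_x$ near $b$, which is a sum of terms $z^{1-w}v(z)\,e$ with $v$ holomorphic. If $\chi_b$ is a cut-off function equal to $1$ near $b$, then
\begin{equation}\label{eq:lift}
\widetilde\omega_x:=\omega_x-\sum_b\nabla(\chi_bP_b)
\end{equation}
has compact support. Thus the class $[\omega_x]\in \mathrm H^1(\Sigma_x,\bL_x)$ is parabolic. Its periods along compact cycles are holomorphic in $x$, so $x\mapsto[\omega_x]$ is a holomorphic section of $\bV(\bU)\otimes\OO_F$.

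\begin{lemma}\label{lemma:nonzero}
We have $[\omega_x]\neq0$ for every $x\in F$.
\end{lemma}

\begin{proof}
Suppose that $\omega_x=\nabla(\varphi\otimes\mathbf 1)$ for a section $\varphi$ of $\EE$ over $\Sigma_x$, which is necessarily holomorphic and non-zero. Near a puncture $b$, the section $\varphi\otimes\mathbf 1-P_b$ is flat and single-valued.

At $b=x_i$ there is no non-zero such section. The shape of $P_b$ then shows that $\varphi$ extends holomorphically to $x_i$ and vanishes there. At $b=a_j$, for $0\leqslant j\leqslant s$, such a section is a multiple of the flat section of $\bL_x$ of local weight $0$. Let $(\epsilon_1,\epsilon_2)=(z^{-w_1}e_1,z^{-w_2}e_2)$ be the local frame of $\EE$ at $a_j$, with $w_1<w_2$. We obtain
\[\varphi=v_1(z)\,\epsilon_1+z\,v_2(z)\,\epsilon_2\]
with $v_1,v_2$ holomorphic. Since $\nabla\epsilon_i=-w_i\epsilon_i\,\dd z/z$, the Wronskian $\varphi\wedge\nabla\varphi$ has no pole at $a_j$.

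Hence $\varphi\wedge\nabla\varphi$ is a holomorphic section of the line bundle $\det\EE\otimes\Omega^1$, of degree $1$. It vanishes at the $d\geqslant2$ points $x_i$, so it is zero. Then $\varphi$ generates a flat line subbundle, which contradicts the irreducibility of $\bU$.
\end{proof}

For $\theta\in\mathbb R$, let $F_\theta\subset F$ be the set of $x$ such that $t\mapsto\operatorname{Im}(e^{-\iu\theta}t)$ is injective on $\{a_1,\dots,a_s,x_1,\dots,x_d\}$. It has finitely many components, and each is an open convex polyhedron. Any $\binom{s+d}2+1$ distinct values of $\theta$ in $[0,\pi)$ give a cover of $F$.

\begin{lemma}\label{lemma:decay}
Let $Q$ be a component of $F_\theta$, and fix a norm on the constant local system $\bV(\bU)|_Q$. There is a constant $B$ such that
\[\big\|[\omega_x]\big\|\leqslant B\prod_{i=1}^d(1+|x_i|)^{-\nu}\qquad\mbox{for all }x\in Q.\]
\end{lemma}

\begin{proof}
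Let $x\in Q$. The rays $R_b=b+e^{\iu\theta}\mathbb R_{>0}$, where $b$ runs through the finite punctures, are disjoint and closed in $\Sigma_x$. Their complement is homeomorphic to an open disc, whose $\mathrm H^1_c$ vanishes. So integration along the rays is an injective map
\[\mathrm H^1_c(\Sigma_x,\bL_x)\longrightarrow\bigoplus_b \mathrm H^0(R_b,\bL_x),\]
and these maps form a morphism of constant local systems on $Q$. In a flat frame along a ray, the primitives in \eqref{eq:lift} tend to zero at both ends. Hence $[\widetilde\omega_x]$ is sent to the tuple of improper integrals $\int_{R_b}\omega_x$, and it suffices to bound these in a flat trivialization over $Q$.

Choose a flat frame of $\bU$ on the plane slit along $R_{a_1},\dots,R_{a_s}$, and extend it to each slit from one side. The rays $R_{x_i}$ never meet the slits. Choose also a branch $\kappa$ on each ray, continuously in $x\in Q$. In this frame $\eta=u(t)\,\dd t$, where $u$ is independent of $x$, and $|u|$ is bounded by a constant multiple of
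\[g(t)=(1+|t|)^{|\beta|+d\nu-2}\prod_{j=1}^s|t-a_j|^{-\beta_j}.\]
Note that $g(t)=O(|t|^{-1-\delta})$ at infinity, where $\delta=1-\beta_0-d\nu>0$. By H\"older's inequality,
\[\int_{R_b}g(t)\prod_{i=1}^d|t-x_i|^{-\nu}\,|\dd t|\leqslant\prod_{i=1}^d\Phi(x_i)^{1/d},\qquad\Phi(y):=\sup_\Lambda\int_\Lambda g(t)\,|t-y|^{-d\nu}\,|\dd t|,\]
where $\Lambda$ runs through the real affine lines in $\C$. It remains to show that $\Phi(y)=O((1+|y|)^{-d\nu})$.

For $y$ in a bounded set we use the decay of $g$ and the inequality
\[|t-a_j|^{-\beta_j}|t-y|^{-d\nu}\leqslant|t-a_j|^{-\beta_j-d\nu}+|t-y|^{-\beta_j-d\nu}.\]
By \eqref{eq:W3} these exponents are greater than $-1$, so $\Phi$ is bounded on bounded sets. In the same way $\int_\Lambda g\,|\dd t|$ is bounded independently of $\Lambda$. For large $|y|$, the part of $\Lambda$ where $|t-y|\geqslant|y|/2$ therefore contributes $O(|y|^{-d\nu})$. On the remaining part $g=O(|y|^{-1-\delta})$, so it contributes $O(|y|^{-1-\delta}\,|y|^{1-d\nu})$.
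\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
Suppose that the monodromy is finite. After replacing $C$ by a finite \'etale cover, we may assume that $\psi^*\bV(\bU)$ is constant. The section $[\omega]$ then pulls back to a holomorphic map $v\colon C\to\C^N$, which vanishes nowhere by Lemma \ref{lemma:nonzero}.

Finitely many sets $Q$ as in Lemma \ref{lemma:decay} cover $F$. Each $\psi^{-1}(Q)$ is semi-algebraic, so it has finitely many connected components. On each component, the trivialization of $\psi^*\bV(\bU)$ differs from the one coming from $Q$ by a constant matrix. Hence there is a constant $B'$ with
\[\|v\|\leqslant B'\prod_{i=1}^d(1+|x_i\circ\psi|)^{-\nu}\qquad\mbox{on }C.\]
So $v$ is bounded. It extends to the smooth compactification of $C$ and is therefore constant. But some $x_i\circ\psi$ is a non-constant regular function, hence unbounded. The inequality then gives $v=0$, a contradiction.
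\end{proof}

\subsection{Proof of Theorem \ref{thm:main2}}

Let $X$, $f$ and $\Xi$ be as in Section \ref{sec:constr}. The homeomorphism is given by Proposition \ref{prop:open}. Let $\rho=\rho_\bU$ with $\bU\in\MM(\alpha,\mu)$. Property (1) follows from Proposition \ref{prop:dense}, since the Zariski closure of a compact subgroup of $\U(N)$ is its complexification.

Let $C\subset X$ be an irreducible curve not contained in $\Xi$. A dense open subset of its normalization is mapped by $f$ to $F$, and this map is not constant. By Proposition \ref{prop:X}, the pull-back of $\rho$ to this open set is the monodromy of the pull-back of $\bV(\bU)$. So (2) follows from Theorem \ref{thm:curves}.

For (3), let $\bar\rho\colon\pi_1(X')\to\PGL(N,\C)$ be induced by $h^*\rho$. The image of $\pi_1(X')$ has finite index in $\pi_1(X)$ because $h$ is surjective. So $\bar\rho$ is Zariski dense by (1). Suppose that $h^*\rho$ is a subquotient of a tensor product $\rho_1\otimes\dots\otimes\rho_m$ as in the statement, and put $K_i=\ker\rho_i$.

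We claim that $\bar\rho(K_i)$ is non-trivial. If $\rho_i$ has virtually solvable image, this holds because the image of $\bar\rho$ is not virtually solvable. Suppose that $\rho_i$ is pulled back by $g\colon X'\to S$ with $\dim S<d$. Choose $y\in X'$ such that $h(y)\notin\Xi$ and the fibre of $h$ through $y$ has dimension $\dim X'-d$. An irreducible component through $y$ of the fibre of $g$ has larger dimension. So it contains an irreducible curve $C'$ through $y$ which is not contracted by $h$. The fundamental group of the normalization of $C'$ maps into $K_i$. It also maps onto a subgroup of finite index in the fundamental group of the normalization of $h(C')$. By (2), $h^*\rho$ is infinite on $K_i$. As $\det\rho$ has finite image, $\bar\rho(K_i)$ is infinite too, and the claim follows.

Since $K_i$ is normal and $\PGL(N,\C)$ is simple, $\bar\rho(K_i)$ is Zariski dense. If two normal subgroups $K,K'$ have Zariski dense image, then so does $[K,K']\subset K\cap K'$. By induction $K_1\cap\dots\cap K_m$ has Zariski dense image. But this group acts trivially on every subquotient of $\rho_1\otimes\dots\otimes\rho_m$, a contradiction. \qed

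\section{Projective spaces as components of character varieties}\label{sec:proj}

\subsection{The underlying bundle for small weights}

For $\varepsilon=(\varepsilon_0,\dots,\varepsilon_s)\in(0,1)^{s+1}$, let
\[\mathcal R(\varepsilon)=\left\{(g_j)\in\SU(2)^{s+1}\ \middle|\ g_0\cdots g_s=1,\ g_j\mbox{ has eigenvalues }e^{\pm\pi\iu\varepsilon_j}\right\}\big/\,\SU(2).\]
By the Mehta--Seshadri theorem \cite{MS}, $\mathcal R(\varepsilon)$ is homeomorphic to the moduli space of semistable parabolic bundles $(E,(l_j))$ on $\CP^1$. Here $E$ has rank two and trivial determinant, and $l_j\subset E_{a_j}$ is a line. Semistability means that every line subbundle $L$ satisfies
\begin{equation}\label{eq:ss}
\deg L+\frac12\sum_{L_{a_j}=l_j}\varepsilon_j-\frac12\sum_{L_{a_j}\neq l_j}\varepsilon_j\leqslant0.
\end{equation}
The next lemma is well known, see \cite{Bau}. We include its short proof.

\begin{lemma}\label{lemma:chamber}
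The space $\mathcal R(\varepsilon)$ is homeomorphic to $\CP^{s-2}$ whenever
\begin{equation}\label{eq:chamber}
|\varepsilon|<2,\qquad 0<\varepsilon_1+\dots+\varepsilon_s-\varepsilon_0<2\min_{j\geqslant1}\varepsilon_j.
\end{equation}
\end{lemma}

\begin{proof}
As $|\varepsilon|<2$, inequality \eqref{eq:ss} fails if $\deg L\geqslant1$ and holds strictly if $\deg L\leqslant-1$. So a semistable $E$ is trivial, and the $l_j$ are points of $\CP^1$. They are semistable if and only if no point carries total weight greater than $|\varepsilon|/2$. By \eqref{eq:chamber}, this means that $l_j\neq l_0$ for $j\geqslant1$ and that $l_1,\dots,l_s$ are not all equal, and then all the inequalities are strict. Putting $l_0=\infty$, we identify the moduli space with the quotient of $\C^s$ minus its diagonal line by the affine group. This is $\CP^{s-2}$.
\end{proof}

The open set \eqref{eq:chamber} is non-empty: it contains the small positive multiples of $(s-1,1,\dots,1)$.

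\subsection{Proof of Theorem \ref{thm:main}}

Put $s=N-2d+3\geqslant3$. By Theorem \ref{thm:main2}, it suffices to find a weight satisfying (W1)--(W3) such that $|\alpha|+2d\mu=p+2$ and $\MM(\alpha,\mu)\cong\CP^{s-2}$. We regard weights as torsion points of the connected compact torus
\[\mathbb T=\left\{(\alpha,\mu)\in(\mathbb R/\Z)^{s+2}\ \middle|\ \alpha_0+\dots+\alpha_s+2d\mu=0\right\}.\]

Since $2\leqslant p+2\leqslant(s+1)+2(d-1)$, we can write $p+2=\#J+2m$ with $J\subset\{0,\dots,s\}$ and $1\leqslant m\leqslant d-1$. For $\varepsilon\in(0,1)^{s+1}$ satisfying \eqref{eq:chamber}, put
\[\alpha_j=\begin{cases}1-\varepsilon_j&\mbox{if }j\in J,\\ \varepsilon_j&\mbox{if }j\notin J,\end{cases}\qquad\mu=\frac{p+2-|\alpha|}{2d}.\]
Then $|2d\mu-2m|\leqslant|\varepsilon|<2$, so $0<\mu<1$. These tuples form a non-empty open set $\mathcal W\subset\mathbb T$.

Let $(\alpha,\mu)\in\mathcal W$ be rational. The monodromy matrices of a unitary local system of this type can be written as $\zeta^de^{\pi\iu\alpha_0}g_0$ and $e^{\pi\iu\alpha_j}g_j$ for $j\geqslant1$, where $g_j\in\SU(2)$ has eigenvalues $e^{\pm\pi\iu\alpha_j}$. Their product is $1$ if and only if $g_0\cdots g_s=(-1)^p$. Since $\#J\equiv p$ modulo $2$, changing the sign of $g_j$ for $j\in J$ identifies $\MM(\alpha,\mu)$ with $\mathcal R(\varepsilon)$. So $\MM(\alpha,\mu)\cong\CP^{s-2}$ by Lemma \ref{lemma:chamber}.

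The characters $k\mu$, $\alpha_j+k\mu$ and $d\mu+\sum_{j\in J'}\alpha_j$ which appear in (W1) and (W2) are non-trivial on $\mathbb T$. So these two conditions fail only on a closed nowhere dense set. Removing it from $\mathcal W$ leaves a non-empty open set $\mathcal W'$.

The tuples $(\beta,\nu)\in(0,1)^{s+2}$ satisfying \eqref{eq:W3} form another open set $\mathcal W''\subset\mathbb T$. It is non-empty because $s+1\geqslant4$: take $\nu$ small and $\beta_j=(3-2d\nu)/(s+1)$.

It remains to find a point of $\mathcal W'$ with a Galois conjugate in $\mathcal W''$. The map $(u,v)\mapsto(u+v,u-v)$ from $\mathbb T^2$ to itself is continuous and surjective. The points whose order is a power of $2$ are dense in $\mathbb T$, and so are those whose order is a power of $3$. Hence there are $u$ of order $2^a$ and $v$ of order $3^b$ with
\[u+v\in\mathcal W',\qquad u-v\in\mathcal W''.\]
Take $(\alpha,\mu)=u+v$, so that $\ell=2^a3^b$. Choose $c\equiv1$ modulo $2^a$ and $c\equiv-1$ modulo $3^b$. Then $c$ is prime to $\ell$ and $c\cdot(\alpha,\mu)=u-v$ in $\mathbb T$, so (W3) holds. Since $s-2=N-2d+1$, Theorem \ref{thm:main} follows. \qed

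\end{document}
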